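\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\EE}{\mathbb{E}}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\parbf}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Nonsmoothable CAT(0) 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct $\CAT(0)$ manifolds of every dimension $n\ge4$ that are not limits of Riemannian manifolds with curvature bounded above and injectivity radius bounded below.
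One conical singularity is enough.
In dimension 3, we show that all tangent cones are such limits.
\end{abstract}

\section{Introduction}

A proper length space will be called \emph{smoothable} if it is a pointed Gromov--Hausdorff limit of complete Riemannian manifolds with sectional curvature at most $\kappa$ and injectivity radius at least $\rho$, for some fixed $\kappa\in\RR$ and $\rho>0$.
We put no restriction on the dimensions of these manifolds.

A smoothable space has curvature bounded above in the sense of Alexandrov.
The \emph{smoothing problem} asks if the converse holds for topological manifolds.
The answer is affirmative for surfaces, and counterexamples to smoothing within the same dimension are known starting from dimension 5.
We settle the 4-dimensional case.

Denote by $|x-y|_X$ the distance between points $x$ and $y$ in a metric space~$X$.
A map $f\colon X\to X'$ has \emph{distortion} at most $\lambda$ if there is $a>0$ such that
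\[a\cdot|x-y|_X\le |f(x)-f(y)|_{X'}\le \lambda\cdot a\cdot|x-y|_X\]
for all $x,y\in X$.
A \emph{polyhedral space} is a complete length space with a locally finite triangulation by Euclidean simplices.

\begin{maintheorem}\label{thm:main}
For every $n\ge 4$, there is a nonsmoothable space in each of the following classes:
\begin{itemize}
\item[(a)] $\CAT(0)$ cones over smooth Riemannian metrics on $\Sph^{n-1}$;
\item[(b)] closed $n$-dimensional PL manifolds with a locally $\CAT(0)$ polyhedral metric.
\end{itemize}

Moreover, given $\lambda\ge 1$, the space can be chosen with a point such that no neighborhood of this point maps into a smoothable space with distortion at most $\lambda$.
\end{maintheorem}

There is also a large-scale version.
Recall that a \emph{Hadamard manifold} is a complete simply connected Riemannian manifold with nonpositive sectional curvature.

\begin{theorem}\label{thm:coarse}
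For every $n\ge4$, there is a polyhedral $\CAT(0)$ space that is homeomorphic to $\RR^n$ and has no coarse embedding into a Hadamard manifold of any dimension.
\end{theorem}

The cone in \ref{thm:main}(a) is its own tangent cone at the tip.
By the next theorem, 4 is the least dimension in which a tangent cone of a manifold can be nonsmoothable.

\begin{theorem}\label{thm:3D}
Let $X$ be a topological manifold of dimension $n\le 3$ with a metric of curvature bounded above.
Then every tangent cone of $X$ is a pointed Gromov--Hausdorff limit of $n$-dimensional Hadamard manifolds.
\end{theorem}

We do not decide whether every such 3-manifold is itself smoothable.

A detailed treatment of surfaces was given by Saajid Chowdhury, Hechen Hu, Matthew Romney, and Adam Tsou \cite{CHRT}.
Spaces with two-sided curvature bounds were smoothed by Igor Nikolaev \cite{nikolaev}.

The closest earlier result is due to Alexander Lytchak and Koichi Nagano \cite[Theorem~1.3]{LN}.
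They proved that if the approximating manifolds have dimension $n$, then every space of directions in the limit is homeomorphic to $\Sph^{n-1}$.
This rules out double suspensions over homology spheres with nontrivial fundamental group, and gives the counterexamples for $n\ge5$ mentioned above.
This obstruction vanishes for all 4-manifolds \cite{LN}, and for both classes in \ref{thm:main} in any dimension.
Michael Davis, Tadeusz Januszkiewicz, and Jean-Fran\c{c}ois Lafont \cite{DJL} found closed locally $\CAT(0)$ 4-manifolds that carry no Riemannian metric of nonpositive curvature.
Their obstruction lies in the fundamental group and concerns only the bound $\kappa=0$.
Ours is local, and it applies to every $\kappa$.

We use a quadratic inequality for the distances in a finite point array.
It says that an expander stays an expander for maps into Hadamard manifolds;
this idea is due to Mu-Tao Wang \cite{wang} and Mikhael Gromov \cite{gromov}, see also \cite{IN}.
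Singular $\CAT(0)$ spaces that violate it were built from cones over graphs by Gromov \cite{gromov} and Takefumi Kondo \cite{kondo}.
Our task is to place such cones in a 4-manifold.
For (a), we replace the graph with a hyperbolic surface and realize it as a convex subset of a Riemannian $\CAT(1)$ sphere.
For (b), we thicken a two-dimensional polyhedron.
Theorem~\ref{thm:3D} is proved by means of convex spacelike hypersurfaces in $\RR^{3,1}$.

Standard facts on $\CAT(\kappa)$ spaces can be found in \cite{BH}.

\section{Expanders}

Let $(x,y)$ be a pair of random points in a finite subset of a metric space $L$.
Assume that $x$ and $y$ have the same distribution, and denote by $x'$ an independent copy of $x$.
The pair will be called an \emph{$\eps$-expander} if
\begin{itemize}
\item[(i)] $\EE|f(x)-f(x')|^2\le 6\cdot\EE|f(x)-f(y)|^2$ for any function $f\colon L\to\RR$;
\item[(ii)] $\EE|x-y|_L^2\le\eps^2$;
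\item[(iii)] $|x-x'|_L\ge\tfrac\pi3$ with probability at least $\tfrac12$.
\end{itemize}
Summing over coordinates, we see that (i) holds for maps to any Euclidean space.

\begin{claim}\label{clm:expanders}
For any $\eps>0$, one can find an $\eps$-expander in
\begin{itemize}
\item[(a)] a closed connected orientable surface with negative curvature and injectivity radius $\pi$;
\item[(b)] a finite connected metric graph with equal edges of length at most $\eps$ and shortest cycle of length $2\cdot\pi$.
In this case $x$ and $y$ are the ends of a random edge.
\end{itemize}
\end{claim}

\begin{proof}
(a) There is a sequence of closed connected orientable hyperbolic surfaces with first Laplace eigenvalue at least $\tfrac3{16}$ and systole $\ell\to\infty$.
Indeed, one can take principal congruence covers of a compact arithmetic surface;
the eigenvalue bound follows from Selberg's theorem and the Jacquet--Langlands correspondence, see \cite{bergeron}.

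Choose $x$ uniformly on such a surface, and let $y$ be distributed according to the heat kernel at time 1 centered at $x$.
By the spectral theorem,
\[\EE|f(x)-f(y)|^2\ge(1-e^{-3/16})\cdot\EE|f(x)-f(x')|^2\]
for any bounded measurable $f$; note that $1-e^{-3/16}>\tfrac16$.
Further, $\EE|x-y|^2$ is at most the second moment of the heat kernel in $\HH^2$, which is a universal constant.
Finally, open balls of radius $\tfrac\ell2$ are embedded.
Therefore, the probability that $|x-x'|<\tfrac\ell4$ is at most $(\cosh\tfrac\ell4-1)/(\cosh\tfrac\ell2-1)$, which tends to zero.

Take $\ell$ large and rescale the surface by the factor $\tfrac{2\cdot\pi}\ell$.
It remains to apply to $x$ and $y$ a measurable map with finite image that is sufficiently close to the identity.

(b) By \cite{LPS}, there are connected 6-regular graphs with girth $\ell\to\infty$ such that the second eigenvalue of the adjacency matrix is at most $2\cdot\sqrt5$.
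Give each edge length $\tfrac{2\cdot\pi}\ell$, and let $(x,y)$ be a uniformly chosen oriented edge.
Condition (i) holds since $1-\tfrac{\sqrt5}3>\tfrac16$, and (ii) holds for large $\ell$.
Balls of radius less than $\pi$ are trees.
Counting their vertices, we get that the fraction of all vertices that lie in a ball of radius $\tfrac\pi3$ tends to zero.
Whence (iii) follows.
\end{proof}

The following lemma is a local version of the inequality in \cite{wang,gromov}.

\begin{lemma}\label{lem:poincare}
Let $M$ be a complete Riemannian manifold with sectional curvature at most $\kappa>0$ and injectivity radius at least $\rho$; set
$\delta=\tfrac1{10}\cdot\min\{\rho,\tfrac1{\sqrt\kappa}\}$.
Suppose that $(x,y)$ meets (i), and $u$ maps its set of values to a subset of $M$ with diameter less than $\delta$.
Then
\[\EE|u(x)-u(x')|_M^2\le 18\cdot\EE|u(x)-u(y)|_M^2.\]

If $M$ is a Hadamard manifold, then no assumption on the diameter is needed.
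\end{lemma}

\begin{proof}
Let $b$ be a minimum point of the function $z\mapsto\EE|z-u(x)|_M^2$.
The minimal value is less than $\delta^2$.
Therefore, the image of $u$ lies in the ball $B(b,2\cdot\delta)$, and minimizing geodesics between its points lie in $B(b,4\cdot\delta)$.

By the Rauch comparison, the differential of $\log_b$ has norm at most $\tfrac{0.4}{\sin 0.4}<\sqrt{3/2}$ in $B(b,4\cdot\delta)$.
Set $v=\log_b\circ\,u$.
Since $b$ is a critical point, $\EE v(x)=0$.
It follows that
\begin{align*}
\EE|u(x)-u(x')|_M^2
&\le\EE\bigl(|v(x)|+|v(x')|\bigr)^2\le 4\cdot\EE|v(x)|^2=
\\
&=2\cdot\EE|v(x)-v(x')|^2\le 12\cdot\EE|v(x)-v(y)|^2\le
\\
&\le 18\cdot\EE|u(x)-u(y)|_M^2.
\end{align*}

In a Hadamard manifold, $\delta$ can be taken arbitrarily large.
\end{proof}

Denote by $\Cone L$ the Euclidean cone over $L$, and by $r\cdot x$ its point at distance $r$ from the tip in the direction $x\in L$.
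By Berestovskii's theorem, $\Cone L$ is $\CAT(0)$ if $L$ is $\CAT(1)$.

\begin{corollary}\label{cor:obstruction}
Suppose that $L$ contains an $\eps$-expander, and a neighborhood of the tip of $\Cone L$ maps into a smoothable space with distortion at most $\lambda$.
Then $\lambda\ge\tfrac1{6\cdot\eps}$.
\end{corollary}

\begin{proof}
Let $f$ be the map, and let $a$ be the constant in the definition of distortion.
Choose manifolds $M_i$ that converge to the target and have a common value $\delta$ in \ref{lem:poincare}.
Fix $r>0$ such that $f$ is defined on the sphere of radius $r$ and $2\cdot\lambda\cdot a\cdot r<\delta$.

Set $u(x)=f(r\cdot x)$.
Recall that
\[|r\cdot x-r\cdot y|_{\Cone L}=2\cdot r\cdot\sin\bigl(\tfrac12\cdot\min\{\pi,|x-y|_L\}\bigr).\]
By (ii) and (iii),
\[\EE|u(x)-u(y)|^2\le(\lambda\cdot a\cdot r\cdot\eps)^2
\quad\text{and}\quad
\EE|u(x)-u(x')|^2\ge\tfrac12\cdot(a\cdot r)^2.\]

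The values of $u(x)$ form a finite array with diameter less than $\delta$.
It is a limit of arrays in $M_i$, so it satisfies the inequality in \ref{lem:poincare}.
Whence $\tfrac12\le18\cdot\lambda^2\cdot\eps^2$.
\end{proof}

\section{Smooth thickening}

\begin{lemma}\label{lem:smooth}
Let $F$ be a closed connected orientable surface with nonpositive curvature and injectivity radius at least $\pi$.
Then for any $m\ge3$ there is a smooth Riemannian $\CAT(1)$ manifold $L$ that is diffeomorphic to $\Sph^m$ and contains $F$ as a Riemannian submanifold such that
\[\min\{\pi,|x-y|_L\}=\min\{\pi,|x-y|_F\}\]
for any $x,y\in F$.
\end{lemma}

We will inflate the whole sphere, and then shrink it back along the surface.

\begin{proof}
Denote by $g_F$ the metric tensor of $F$, and by $B_R$ the closed ball of radius $R$ centered at the origin of $\RR^{m-2}$.
Embed $F$ in $\Sph^3\subset\Sph^m$.
The normal bundle is trivial.
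Therefore, there is a Riemannian metric $g$ on $\Sph^m$ such that a tubular neighborhood of $F=\{0\}\times F$ is the product $B_1\times F$ with the metric $|dt|^2+g_F$.

Let $R$ be large.
In the metric $R^2\cdot g$, the same neighborhood is $B_R\times F$ with $|dt|^2+R^2\cdot g_F$.
Fix a smooth function $\psi\colon B_1\to[0,1]$ that vanishes on $B_{1/3}$ and equals 1 outside of $B_{2/3}$.
Let us change the metric on $B_R\times F$ to the warped product
\[|dt|^2+f^2\cdot g_F,
\qquad\text{where}\qquad
f(t)=R^{\psi(t/R)}.\]
Nothing has changed outside of $B_{2\cdot R/3}\times F$, so we get a smooth Riemannian sphere~$L$.
Note that $f\ge1$.

Since the base is flat and the fiber has nonpositive curvature, the Bishop--O'Neill formula \cite[Section~7]{BO} bounds the sectional curvature of the warped product from above by
\[\frac{\|\Hess f\|}{f}\le\|\Hess\log f\|+|\nabla\log f|^2=O\left(\frac{(\log R)^2}{R^2}\right).\]
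In the rest of $L$, the curvature is $O(R^{-2})$.
So we can assume that $L$ has sectional curvature at most 1.

Suppose $\gamma$ is a nonconstant closed geodesic in $L$ that is shorter than $2\cdot\pi$.
For large $R$, the metric $R^2\cdot g$ has no such geodesics.
Therefore, $\gamma$ meets $B_{2\cdot R/3}\times F$, and so it lies in $B_R\times F$.
Denote by $\gamma_F$ its projection to $F$.
As in any warped product, the value $f^2\cdot|\gamma_F'|_{g_F}$ is constant, and $\gamma_F$ is a reparametrized geodesic.
If the constant vanishes, then $\gamma$ is a closed geodesic in the Euclidean ball $B_R$, which is impossible.
Otherwise, $\gamma_F$ is a closed geodesic in $F$, so its length is at least $2\cdot\pi$.
Since $f\ge1$, the same holds for $\gamma$ --- a contradiction.

A compact length space with curvature at most 1 and without closed geodesics shorter than $2\cdot\pi$ is $\CAT(1)$ \cite[II.4.16]{BH}.
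Whence $L$ is $\CAT(1)$.

Finally, a curve shorter than $\pi$ that starts on $F$ stays in $B_R\times F$.
The projection to $F$ does not increase its length.
Since $f(0)=1$, the last statement follows.
\end{proof}

\section{Polyhedral thickening}

The construction in this section is a variant of the relative hyperbolization by Bizhong Hu \cite{hu};
the passage to a closed manifold is the reflection trick of Michael Davis \cite{davis}.
We need to control the dimension and the topology, so we give complete proofs.
For the PL terminology, see \cite{RS}.

\parbf{Construction.}
Let $Y$ be a polyhedral $\CAT(0)$ space with a proper PL embedding into $\RR^n$.
After a subdivision, we can assume that $Y$ is a subcomplex of a triangulation $T$ of $\RR^n$.
Passing to the barycentric subdivision, we can assume that $Y$ and all subcomplexes of its original triangulation are \emph{full};
that is, each of them contains every simplex of $T$ spanned by its vertices.

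Denote by $W$ the set of simplices of $T$ that meet $Y$ but do not lie in $Y$.
For $\sigma\in W$, the intersection $Y_\sigma=Y\cap\sigma$ is a simplex of $Y$.
A line segment in a simplex is a local geodesic in $Y$; therefore, $Y_\sigma$ is convex in $Y$.

Consider the set $N$ of all pairs $(y,t)$, where $y\in Y$ and $t=(t_\sigma)_{\sigma\in W}$ is an array of nonnegative numbers such that the simplices with $t_\sigma>0$ form a chain
\[y\in\sigma_1\subset\dots\subset\sigma_k;\]
the chain may be empty.
The set $N$ is a locally finite union of Euclidean cells: the simplices of $Y$ and the products $Y_{\sigma_1}\times[0,\infty)^k$.
We equip it with the length metric induced from $Y\times\ell^2(W)$.

Observe that the projection $N\to Y$ is short.
Therefore, the inclusion $Y=Y\times\{0\}\hookrightarrow N$ is distance-preserving.
It also follows that a bounded set meets only finitely many cells; in particular, $N$ is proper.

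\begin{claim}\label{clm:cat}
$N$ is $\CAT(0)$.
\end{claim}

\begin{proof}
Denote by $N_k$ the part of $N$ where $t_\sigma=0$ for all $\sigma$ of dimension less than $k$; equip it with its own length metric.
Note that $N_{n+1}=Y$ and $N_1=N$.

Assume that $N_{k+1}$ is $\CAT(0)$.
Given a $k$-dimensional simplex $\sigma\in W$, set
\[A_\sigma=\{\,(y,t)\in N_{k+1}\mid y\in Y_\sigma,\ \text{and}\ t_\tau=0\ \text{unless}\ \tau\supset\sigma\,\}.\]
Let us move $y$ to its closest point in $Y_\sigma$, and replace $t_\tau$ with zero whenever $\tau\not\supset\sigma$.
If $\tau\supset\sigma$, then $Y_\tau\supset Y_\sigma$;
therefore, we have defined a retraction $N_{k+1}\to A_\sigma$.
It is a restriction of a short self-map of $Y\times\ell^2(W)$, so it does not increase lengths.
Since geodesics in $N_{k+1}$ are unique, $A_\sigma$ is closed and convex.
In particular, $A_\sigma\times[0,\infty)$ is $\CAT(0)$.

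A chain has at most one simplex of dimension $k$.
Therefore, $N_k$ is obtained from $N_{k+1}$ by attaching the products $A_\sigma\times[0,\infty)$ along the sets $A_\sigma$.
A geodesic triangle meets only finitely many of them.
By Reshetnyak's gluing theorem, $N_k$ is $\CAT(0)$.
\end{proof}

\begin{claim}\label{clm:manifold}
$N$ is an $n$-dimensional PL manifold without boundary.

Moreover, if $Y$ is the union of an increasing sequence of finite collapsible subcomplexes of its original triangulation, then $N$ is homeomorphic to $\RR^n$.
\end{claim}

\begin{proof}
Choose an interior point $v_\sigma$ in each simplex $\sigma$ of $T$ that does not lie in~$Y$.
Let $T'$ be the corresponding derived subdivision of $T$ relative to $Y$.
Its simplices are the joins $\alpha*v_{\sigma_1}*\dots*v_{\sigma_k}$, where $\alpha$ is a simplex of $Y$ or the empty set, and $\alpha\subset\sigma_1\subset\dots\subset\sigma_k$.
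Denote by $U$ the open star of $Y$ in $T'$; it is an open subset of $\RR^n$.

From the description of simplices, the map
\[(y,t)\mapsto\frac{y+\sum t_\sigma\cdot v_\sigma}{1+\sum t_\sigma}\]
is a homeomorphism $N\to U$.
Its restriction to each cell is a projective embedding.
Therefore, its differential at any point is a piecewise linear homeomorphism from the tangent cone of $N$ to $\RR^n$.
The first statement follows.

The open star of a finite full subcomplex is homeomorphic to the interior of its regular neighborhood.
If the subcomplex is collapsible, then this neighborhood is a ball \cite[Chapter~3]{RS}.
So, under the additional assumption, $U$ is an increasing union of open sets homeomorphic to $\RR^n$.
By Morton Brown's theorem \cite{brown}, such a union is homeomorphic to $\RR^n$.
\end{proof}

Now suppose $Y$ is compact, so $W$ is finite.
For $t\in[0,2]^W$, set $\hat t_\sigma=\min\{t_\sigma,2-t_\sigma\}$.
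Consider the compact connected polyhedron
\[Z=\{\,(y,t)\in Y\times[0,2]^W\mid(y,\hat t\,)\in N\,\}\]
with the induced length metric.

Each reflection $t_\sigma\mapsto 2-t_\sigma$ is an isometry of $Z$.
Using these reflections, any point can be moved to the region where all $t_\sigma<2$.
In this region, $\hat t_\sigma>0$ if and only if $t_\sigma>0$, so here $Z$ coincides with $N$.
Applying \ref{clm:cat} and \ref{clm:manifold}, we get the following:

\begin{observation}\label{obs:closed}
$Z$ is a closed $n$-dimensional PL manifold with a locally $\CAT(0)$ polyhedral metric.
Since the projection $Z\to Y$ is short, the inclusion $Y=Y\times\{0\}\hookrightarrow Z$ is distance-preserving.
\end{observation}

\section{Convex spacelike cones}

Let $\RR^{3,1}$ be the space $\RR^3\times\RR$ with the scalar product
\[\langle(w,s),(w',s')\rangle=w\cdot w'-s\cdot s'.\]
We view $\HH^3$ as the upper sheet of the hyperboloid $\langle z,z\rangle=-1$.

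Let us call a smooth Riemannian 2-sphere \emph{large} if its curvature is less than 1 and all its closed geodesics are longer than $2\cdot\pi$.
The following theorem was proved by Jean-Marc Schlenker \cite{schlenker};
its polyhedral prototype is due to Craig Hodgson and Igor Rivin \cite{HR}.

\begin{theorem}\label{thm:schlenker}
Any large sphere is isometric to the boundary of a smooth strictly convex compact body in $\HH^3$, equipped with its third fundamental form.
\end{theorem}

We will use it to present a cone as a convex spacelike hypersurface.
Such hypersurfaces and their smooth approximations are used by Nina Lebedeva and Anton Petrunin \cite[Section~4]{LP}, following Anatolii Milka.
The rounding of the tip below is a Lorentzian version of the vertex smoothing in \cite{LMPS}.

\begin{lemma}\label{lem:large}
The cone over a large sphere $\Sigma$ is a pointed Gromov--Hausdorff limit of 3-dimensional Hadamard manifolds.
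\end{lemma}

\begin{proof}
Let $B\subset\HH^3$ be the body provided by \ref{thm:schlenker};
we can assume that $(0,1)$ lies in its interior.
The third fundamental form is the metric induced by the outer unit normal $\nu\colon\partial B\to\RR^{3,1}$.
Consider the convex cone
\[K=\{\,v\in\RR^{3,1}\mid\langle v,z\rangle\le0\ \text{for all}\ z\in B\,\}.\]
A nonzero vector lies in $\partial K$ if and only if it is an outer normal to $B$ at some point;
by strict convexity, this point is unique.
Since $\langle\nu,\nu\rangle=1$, the map $r\cdot z\mapsto r\cdot\nu(z)$ is an isometry from $\Cone\Sigma$ to $\partial K$ with its induced length metric.

On the other hand, $\partial K$ is the graph of the function
\[h(w)=\max\{\,\tfrac{w\cdot w'}{s'}\mid(w',s')\in B\,\}.\]
Note that $h$ is convex and $c$-Lipschitz for some $c<1$.
Away from the origin, it is smooth and positive.

Choose a smooth convex function $\varphi\colon[0,\infty)\to\RR$ that is constant near zero and satisfies $\varphi(s)=s$ for $s\ge1$; note that $0\le\varphi'\le1$.
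The composition $\varphi\circ h$ is smooth, convex, and $c$-Lipschitz.
The metric induced on its graph $H$ lies between $(1-c^2)\cdot|dw|^2$ and $|dw|^2$; in particular, it is Riemannian and complete.
The normal to $H$ is timelike, and the second fundamental form is semidefinite.
By the Gauss formula, $H$ is a Hadamard manifold.

The hypersurfaces $H$ and $\partial K$ coincide outside a compact set.
Therefore, the distances that they induce on $\RR^3$ differ by a bounded amount.
Whence $\tfrac1i\cdot H\to\Cone\Sigma$ as $i\to\infty$.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $\Sigma$ be a $\CAT(1)$ length space homeomorphic to $\Sph^2$.
Then its metric is a uniform limit of metrics of large spheres.
\end{lemma}

\begin{proof}
By \cite{CHRT}, $\Sigma$ has finite area, and its metric is a uniform limit of smooth Riemannian metrics $g_i$ with curvature at most 1;
moreover, the upper limit of the $g_i$-areas of any compact set is at most its area in $\Sigma$.
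Denote by $\rho_i$ the injectivity radius of $g_i$.
It is sufficient to show that $\liminf\rho_i\ge\pi$.
Indeed, in this case the spheres become large after rescaling by suitable factors that tend to 1.

Assume the contrary; passing to a subsequence, we get $\rho_i\to\rho<\pi$.
By Klingenberg's lemma, $g_i$ has a closed geodesic $\gamma_i$ of length $2\cdot\rho_i$ for all large $i$.
Each half of $\gamma_i$ is minimizing, so $\gamma_i$ is an isometrically embedded circle.

If $\rho>0$, then a partial limit of $\gamma_i$ is an isometrically embedded circle of length $2\cdot\rho<2\cdot\pi$.
This cannot happen in a $\CAT(1)$ space.

Suppose $\rho=0$.
Cover $\Sigma$ by the interiors of finitely many closed topological discs, each of area less than 1.
For large $i$, the curve $\gamma_i$ lies in one of them, so it bounds a disc of $g_i$-area less than 1.
By the Gauss--Bonnet formula, this area is at least $2\cdot\pi$ --- a contradiction.
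\end{proof}

\section{Proof assembling}

\begin{proof}[Proof of \ref{thm:main}]
Choose a positive $\eps<\tfrac1{6\cdot\lambda}$.

(a) Let $F$ be the surface provided by \ref{clm:expanders}(a).
Apply \ref{lem:smooth} with $m=n-1$.
The inclusion $F\hookrightarrow L$ is short and preserves the distances truncated at $\pi$.
Therefore, the $\eps$-expander in $F$ is an $\eps$-expander in $L$.
Since $L$ is $\CAT(1)$, the cone over $L$ is $\CAT(0)$.
By \ref{cor:obstruction}, its tip has the required property; in particular, the cone is not smoothable.

(b) Let $\Gamma$ be the graph provided by \ref{clm:expanders}(b).
For each edge $xy$ of $\Gamma$, consider the flat solid triangle in $\Cone\Gamma$ spanned by the tip, $1\cdot x$, and $1\cdot y$.
Denote by $Y_\eps$ the union of these triangles with the induced length metric.
The space $Y_\eps$ is contractible; the link of its tip is $\Gamma$, and the links of other vertices are trees.
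Therefore, $Y_\eps$ is $\CAT(0)$.

Since $n-1\ge3$, the graph $\Gamma$ has a PL embedding into a hyperplane of $\RR^n$.
Taking the cone, we get a PL embedding $Y_\eps\hookrightarrow\RR^n$.
By \ref{obs:closed}, $Y_\eps$ is isometric to a subset of a closed $n$-dimensional PL manifold $Z$ with a locally $\CAT(0)$ polyhedral metric.
Near the tip, $Y_\eps$ is isometric to $\Cone\Gamma$.
It remains to apply \ref{cor:obstruction}.
\end{proof}

\begin{proof}[Proof of \ref{thm:coarse}]
For each positive integer $j$, take the rescaled space $j\cdot Y_{1/j}$ and attach its tip to the point $j$ of the half-line $[0,\infty)$.
We get a polyhedral $\CAT(0)$ space $Y$.
It has a proper PL embedding into $\RR^n$: place the half-line in a hyperplane, and put small disjoint copies of the cones on one side of it.
The segment $[0,k]$ with the first $k$ cones is collapsible.
By \ref{clm:cat} and \ref{clm:manifold}, $Y$ is isometric to a subset of a polyhedral $\CAT(0)$ space $N$ homeomorphic to $\RR^n$.

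Suppose $u$ is a coarse embedding of $N$ into a Hadamard manifold $M$; that is,
\[\alpha(|p-q|_N)\le|u(p)-u(q)|_M\le\beta(|p-q|_N)\]
for some nondecreasing functions $\alpha,\beta\colon[0,\infty)\to[0,\infty)$ that tend to infinity.
View the $\tfrac1j$-expander as a pair of random vertices $(x,y)$ on the base of $j\cdot Y_{1/j}$.
Then $|x-y|_N\le1$, and $|x-x'|_N\ge j$ with probability at least $\tfrac12$.
By \ref{lem:poincare},
\[\tfrac12\cdot\alpha(j)^2\le18\cdot\beta(1)^2\]
for every $j$ --- a contradiction.
\end{proof}

\begin{proof}[Proof of \ref{thm:3D}]
A tangent cone of $X$ is the cone over a space of directions~$\Sigma$.
The space $\Sigma$ is $\CAT(1)$, and it is homeomorphic to $\Sph^{n-1}$ \cite{LN}.
The case $n=1$ is trivial.
For $n\ge2$, we can pass to the induced length metric on $\Sigma$; this does not change the cone.

If $n=2$, then $\Sigma$ is a circle of length at least $2\cdot\pi$.
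Therefore, $\Cone\Sigma$ is isometric to the graph of $w\mapsto c\cdot|w|$ in $\RR^{2,1}$ for some $0\le c<1$.
Its tip can be rounded as in \ref{lem:large}.

If $n=3$, then by \ref{lem:approx}, $\Cone\Sigma$ is a limit of cones over large spheres.
It remains to apply \ref{lem:large} and pass to a diagonal sequence.
\end{proof}

\section{Remarks}

Since the obstruction is local, it does not depend on the topology of the manifold.
Namely, a neighborhood of the tip in \ref{thm:main}(a) can be planted in any closed smooth manifold of dimension $n\ge4$.
This produces a nonsmoothable metric of curvature bounded above that is smooth and Riemannian away from one point.
Also, taking the hyperbolic cone in place of the Euclidean one, we get a nonsmoothable $\CAT(-1)$ metric on $\RR^n$;
indeed, near the tips these two cones are almost isometric.

By \ref{thm:3D}, a 3-dimensional counterexample could not be detected by its tangent cones.

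\begin{question}
Is every closed 3-manifold with curvature bounded above smoothable?
\end{question}

The spaces of directions in our examples are very far from the unit sphere.
We do not know if this is necessary.

\begin{question}
Given $n\ge4$, is there $\lambda>1$ such that every $\CAT(0)$ space that maps onto $\RR^n$ with distortion at most $\lambda$ is smoothable?
\end{question}

\end{document}
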